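\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\la}{\lambda}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sn}{\mathsf n}

\title[Stable singularity formation without symmetry]{Stable singularity formation for $SO(5)$ Yang-Mills fields in higher dimensions without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Yang-Mills equations with the fixed gauge group $SO(5)$ on $(1+d)$-dimensional Minkowski space. For all sufficiently large $d$ we exhibit an open set of smooth finite energy data, subject to no symmetry, whose evolutions blow up. At a singular point they converge to the self-similar solution that Bizo\'n found in five dimensions. This solution is not mode stable outside the equivariant class. We show instead that a profile whose perturbations grow more slowly than those generated by translations arises from an open set of data once enough space variables are added, provided that the new components of the connection decay. We then verify both conditions for Bizo\'n's solution, for all angular momenta.
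\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $G$ be a compact Lie group, and fix an invariant inner product on its Lie algebra $\mathfrak g$. A $\mathfrak g$-valued 1-form $A$ on Minkowski space $\R^{1+d}$ has curvature $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$ and covariant derivative $\mb D_\mu=\partial_\mu+[A_\mu,\cdot]$. It is a \emph{Yang-Mills field} if
\begin{equation}\label{Eq:YM}
\mb D^\mu F_{\mu\nu}=0 .
\end{equation}
We work in the temporal gauge $A_0=0$ and prescribe $A$ and $E=\partial_tA$ at time $t=-1$. The admissible data form the set
\[
\mc D=\{(A,E)\in H^\infty(\R^d)\times H^\infty(\R^d): \mb D_jE_j=0\}.
\]
They have finite energy, and each of them launches a unique smooth local solution.

For $d\geq5$ the equations are energy supercritical and have self-similar solutions \cite{CST98}. For $d=5$ and $G=SO(5)$, Bizo\'n \cite{Biz02} found the explicit one
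\begin{equation}\label{Eq:Bizon}
A_*(t,x)=\frac{8}{5t^2+3|x|^2}\;x\wedge dx,\qquad (a\wedge b)^{ij}=a^ib^j-a^jb^i,
\end{equation}
which becomes singular at the origin as $t\to0^-$. Bizo\'n-Biernat \cite{BizBie15} found its analogue with gauge group $SO(d)$ for every $d\geq5$. Glogi\'c \cite{Glo23} proved that these solutions are stable, globally in space, within the equivariant class. There \eqref{Eq:YM} is a single radial equation. Equivariant data are very special, however, and such results leave open whether the full system \eqref{Eq:YM} blows up for any open set of data.

\subsection{The main result}
We answer this question for $G=SO(5)$ in high dimensions. Write the points of $\R^d$ as $(x,z)\in\R^5\times\R^{d-5}$. We regard $A_*$ as a solution on $\R^{1+d}$ that is independent of $z$ and has no $dz$ components. Let
\[
\Gamma=\{(t,x,z):-1\leq t<0,\ |(x,z)|\leq -t\}.
\]

\begin{theorem}\label{Thm:Main}
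Let $G=SO(5)$. There is $d_0$ such that for every $d\geq d_0$ there are integers $N'>N>\frac d2$, a number $\omega>0$, and a non-empty set $\mc O\subset\mc D$, open in the topology of $H^{N'}(\R^d)$, with the following properties. Let $A$ be the solution of \eqref{Eq:YM} with data in $\mc O$.
\begin{enumerate}
\item $A$ does not extend to a smooth solution on $[-1,1]\times\R^d$.
\item There is a Poincar\'e transformation $g$ such that $g^*A$ is defined near the base of $\Gamma$, and is gauge equivalent there to a temporal gauge solution $\hat A\in C^\infty(\Gamma)$ satisfying, for $-1\leq t<0$,
\begin{equation}\label{Eq:Conv}
\big\||t|\hat A(t,|t|\cdot)-A_*(-1,\cdot)\big\|_{H^N(\B^d)}+\big\|t^2\hat F(t,|t|\cdot)-F_*(-1,\cdot)\big\|_{H^N(\B^d)}\lesssim|t|^\omega .
\end{equation}
\end{enumerate}
\end{theorem}

We deduce this from a general principle. Let $G$ be any compact group. Let $A_*$ be a smooth temporal gauge solution on $(-\infty,0)\times\R^n$, $n\geq3$, whose components are homogeneous of degree $-1$. Assume that $F_*$ does not vanish identically on the cone $\mc C^n=\{t<0,\ |x|\leq -t\}$, and put $S=t\partial_t+x^j\partial_j$.
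\begin{itemize}
\item A \emph{mode of rate $\la$} is a $\mathfrak g\otimes\mathbb C$-valued solution $a\in C^\infty(\mc C^n)$ of the linearization of \eqref{Eq:YM} at $A_*$, such that $a_0=0$ and $(\mc L_S+\la)^pa=0$ for some $p$. Here $\mc L$ is the Lie derivative.
\item A \emph{scalar mode of rate $\la$} is a $\mathfrak g\otimes\mathbb C$-valued solution $\phi\in C^\infty(\mc C^n)$ of $\mb D^\mu\mb D_\mu\phi=0$, with $\mb D$ belonging to $A_*$, such that $(S+1+\la)\phi=0$.
\end{itemize}
The translations $\partial_\mu A_*$, $0\leq\mu\leq n$, are modes of rate $1$. We consider two conditions.
\begin{itemize}
\item[(H1)] Every mode with $\Re\la\geq1$ is a linear combination of the $\partial_\mu A_*$.
\item[(H2)] There is no non-zero scalar mode with $\Re\la\geq0$.
\end{itemize}
The modes with $0\leq\Re\la<1$ are not restricted. They span a space of finite dimension (see Section \ref{Sec:Linear}), and we denote this dimension by $m$.

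\begin{theorem}\label{Thm:Principle}
If $A_*$ satisfies {\rm(H1)} and {\rm(H2)}, then the conclusions of Theorem \ref{Thm:Main} hold for $G$ and $A_*$ in every dimension $d\geq n+m$.
\end{theorem}

\begin{theorem}\label{Thm:Spectral}
The solution \eqref{Eq:Bizon} satisfies {\rm(H1)} and {\rm(H2)}.
\end{theorem}

Together these give Theorem \ref{Thm:Main} with $d_0=5+m$.

\begin{remark}
The usual route to stable blowup is to show that all modes with $\Re\la\geq0$ come from symmetries. For \eqref{Eq:Bizon} this is false, see Remark \ref{Rem:Neutral}. Theorem \ref{Thm:Principle} shows that it is not necessary. Even a profile with exponentially growing modes can describe singularities for an open set of data in a higher dimension.
\end{remark}

\begin{remark}
We do not compute $m$, so $d_0$ is not explicit. The asymptotics \eqref{Eq:Conv} hold in the past light cone of one singular point, and we do not claim that this point is the first singularity in the time coordinate $t$. Nor do we prove the conjecture of \cite{Biz02} on generic large equivariant data.
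\end{remark}

\subsection{Related results and discussion}
For $d=4$, equivariant blowup was constructed by Krieger-Schlag-Tataru \cite{KST09} and Rapha\"el-Rodnianski \cite{RR12}. For $d=5$, the simulations of Bizo\'n-Tabor \cite{BizTab01} indicated that \eqref{Eq:Bizon} governs generic equivariant blowup. Its equivariant stability in the light cone is due to Donninger \cite{Don14} and Costin-Donninger-Glogi\'c-Huang \cite{CDGH16}. Higher dimensions and larger regions were treated by Glogi\'c \cite{Glo22,Glo23} and Donninger-Ostermann \cite{DO24}. To our knowledge, every published stability result for blowup of \eqref{Eq:YM} assumes equivariance.

The closest result without symmetry concerns wave maps into spheres. Donninger-Moscatelli \cite{DM26} proved stability of the explicit self-similar wave map. They rely on its mode stability \cite{WKD25,DM26b}, which is obtained by decoupling the spectral problem into scalar equations. For semilinear heat equations, lower-dimensional profiles were lifted to higher dimensions by Merle-Rapha\"el-Szeftel \cite{MRS17} and Collot-Merle-Rapha\"el \cite{CMR20}, in a symmetry class and with finite codimension. Here we use the added variables to remove the codimension.

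\subsection{Comments on the proof of the main result}
Let $a^1,\dots,a^m$ be a basis of the modes with $0\leq\Re\la<1$. We perturb the data of $A_*$ by roughly $\varepsilon\sum z_ja^j$. The factor $z_j$ lowers the rate by one, so this perturbation decays in the cone over $z=0$. Moving the cone to $z=\zeta$ adds $\varepsilon\sum\zeta_ja^j$. Whatever unstable component a further small perturbation has, it can therefore be cancelled by the choice of $\zeta$ and of a Poincar\'e frame. Condition (H1) ensures that no other instability depends on $z$. Condition (H2) takes care of the $dz$ components of the connection, whose number grows with $d$. The functional setting follows \cite{Don14,Glo22}, with the high-order dissipativity argument of \cite{MRRS22,DM26}.

For Theorem \ref{Thm:Spectral} we view self-similar solutions as connections on hyperbolic space, as in \cite{CST98}. In five dimensions the spectral problem is self-adjoint for $\Re\la>1$, with the translations at the threshold. This is known in the equivariant case \cite{Biz02,Biz26}. Thus (H1) is essentially a sharp lower bound for the Yang-Mills Hessian, and we prove it without decoupling the equations. Condition (H2) is not a self-adjoint problem. We prove it by a classical Laplace (Darboux) transformation, applied to a matrix potential, and a barrier argument. The barrier needs one explicit inequality in one variable, which is checked in the appendix.

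\subsection{Notation and conventions}
The ball of radius $R$ about the origin of $\R^d$ is $\B^d_R$, and $\B^d=\B^d_1$. Smoothness on a cone or a closed ball is meant up to the boundary, the vertex excepted. Repeated indices are summed. For a square matrix, $\Re X=\frac12(X+X^*)$. On $\mathfrak{so}(5)$ we take the $e_i\wedge e_j$, $i<j$, to be orthonormal.

\section{Passage to similarity variables}
\noindent
Except in Section \ref{Sec:Spectral} and the appendix, $A_*$ is any solution as in Theorem \ref{Thm:Principle}, extended trivially to $(x,z)\in\R^n\times\R^{d-n}$. We treat the spatial curvature $B$ as an independent unknown and consider
\begin{equation}\label{Eq:Sys}
\partial_tA_j=E_j,\qquad \partial_tE_j=\mb D_iB_{ij},\qquad \partial_tB_{ij}=\mb D_iE_j-\mb D_jE_i .
\end{equation}
This is a semilinear symmetric hyperbolic system with speeds at most one. Its solutions satisfy
\begin{equation}\label{Eq:Constr}
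\partial_t(B_{ij}-F_{ij})=0,\qquad \partial_t(\mb D_jE_j)=\tfrac12[F_{ji},B_{ij}].
\end{equation}
Hence the constraints $B_{ij}=F_{ij}$ and $\mb D_jE_j=0$ propagate, and under them \eqref{Eq:Sys} is \eqref{Eq:YM} in the temporal gauge. For a connection $A$ in any gauge we set
\[
\mb U[A]=(A_j,F_{0j},F_{ij})\big|_{t=-1},\qquad \mb U_*=\mb U[A_*].
\]
The gauge transformation that enforces $A_0=0$ and is the identity at $t=-1$ does not change $\mb U[A]$.

Let $\tau=-\log(-t)$ and $\xi=(x,z)/(-t)$, so that $\Gamma$ becomes $[0,\infty)\times\overline{\B^d}$. Writing $(-tA,t^2E,t^2B)=\mb U_*+\Phi(\tau)$, we turn \eqref{Eq:Sys} into
\begin{equation}\label{Eq:Phi}
\Phi'=\mb L\Phi+\mb Q(\Phi),\qquad \mb L=(\mb M^j-\xi^j)\partial_j+\mb V(\xi).
\end{equation}
The matrices $\mb M^j$ are constant and symmetric, and $\xi_j\mb M^j\leq1$ for $|\xi|=1$. The matrix $\mb V$ is smooth and depends only on the first $n$ coordinates. The term $\mb Q$ is a quadratic polynomial in $\Phi$ without derivatives. We write $\partial_z$ for the derivatives in the last $d-n$ coordinates of $\xi$.

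\section{The linear flow in similarity variables}\label{Sec:Linear}

\begin{proposition}\label{Prop:Semigroup}
For every large $N$, the closure of $\mb L$, initially defined on $C^\infty(\overline{\B^d})$, generates a strongly continuous semigroup $\mb S(\tau)$ on $H^N(\B^d)$. Its spectrum in $\{\Re\la\geq0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, with smooth generalized eigenfunctions. If $\mb P$ is the corresponding spectral projection, then there is $\omega>0$ with
\begin{equation}\label{Eq:Dich}
\|\mb S(\tau)(1-\mb P)\|\lesssim e^{-\omega\tau},\qquad \|\mb S(-\tau)\mb P\|\lesssim e^{\omega\tau/2}\qquad(\tau\geq0),
\end{equation}
where $\mb S(-\tau)$ is the inverse of $\mb S(\tau)$ on $\rg\mb P$.
\end{proposition}

\begin{proof}
Integration by parts gives $\Re\ip{\mb L\Phi,\Phi}_{L^2}\leq C_0\|\Phi\|^2_{L^2}$, since the boundary term is non-positive. Moreover $\partial^\gamma\mb L=(\mb L-|\gamma|)\partial^\gamma$ up to terms of order at most $|\gamma|-1$. Use the norm $\|\Phi\|_{H^N}^2=\|\Phi\|^2_{L^2}+\sum_{|\gamma|=N}\|\partial^\gamma\Phi\|_{L^2}^2$. For $N\geq C_0+2$, interpolation yields
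\begin{equation}\label{Eq:Diss}
\Re\ip{\mb L\Phi,\Phi}_{H^N}\leq-\|\Phi\|^2_{H^N}+C\|\Phi\|_{L^2}^2 .
\end{equation}
Smooth data have smooth solutions in $\Gamma$, and by \eqref{Eq:Diss} the solution operator extends to a semigroup for which the smooth functions are a core.

The last term in \eqref{Eq:Diss} equals $\ip{\mb K\Phi,\Phi}_{H^N}$ with $\mb K$ compact. So $\mb L$ is a compact perturbation of a generator with growth bound at most $-1$. For such an operator and $\delta<1$, the spectrum in $\{\Re\la\geq-\delta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and on the complementary spectral subspace the semigroup is $O(e^{-\delta\tau})$ \cite[Sections IV.2 and V.3]{EN00}. This gives \eqref{Eq:Dich}.

The resolvents for two values of $N$ agree on the smaller space, and hence so do the projections. Since these have finite rank and the smaller space is dense, $\rg\mb P$ does not depend on $N$. It therefore consists of smooth functions.
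\end{proof}

We fix such an $N>\frac d2$. The following observation will be used twice:
\begin{equation}\label{Eq:Euler}
f\in C^\infty(\R^d),\quad \Re\mu>0,\quad (x\cdot\nabla+\mu)^pf=0\qquad\Longrightarrow\qquad f=0 .
\end{equation}
For $p=1$ this holds because $f(\epsilon x)=\epsilon^{-\mu}f(x)$, and the general case follows by induction.

\begin{lemma}\label{Lem:Modes}
For $\Re\la\geq0$, the generalized eigenfunctions of $\mb L$ with eigenvalue $\la$ are exactly the linearized data of the modes of rate $\la$ on $\mc C^d$.
\end{lemma}

\begin{proof}
A generalized eigenfunction $V$ defines a solution $\mb S(\tau)V$ for all $\tau\in\R$. This is a smooth solution $(a,e,b)$ of the linearization of \eqref{Eq:Sys} on $\mc C^d$, with $(\mc L_S+\la)^pa=0$. By \eqref{Eq:Constr}, the linearization of $B-F$ is independent of $t$. It is annihilated by a power of $S+2+\la$, so it vanishes by \eqref{Eq:Euler}. The same argument then applies to the linearization of $\mb D_jE_j$, with $S+3+\la$. Thus $a$ is a mode. The converse is immediate.
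\end{proof}

With $d=n$ this shows that $m<\infty$. Let $\mc U\subset\rg\mb P$ be the space of linearized data of the $n$-dimensional modes with $0\leq\Re\la<1$, viewed as functions on $\B^d$. For $X$ in the Poincar\'e algebra $\mathfrak p$ of $\R^{1+d}$, put
\[
\mb TX=\partial_\epsilon\mb U[\exp(\epsilon X)^*A_*]\big|_{\epsilon=0}.
\]

\begin{proposition}\label{Prop:Range}
Assume {\rm(H1)} and {\rm(H2)}. Then $\rg\mb P=\mc U+\mb P\mb T\mathfrak p$, both for the complexified spaces and for their real parts.
\end{proposition}

\begin{proof}
Consider first a generalized eigenfunction with $\Re\la\geq0$ that is independent of $z$. For the corresponding mode the linearized equations split. The $dx$ components form an $n$-dimensional mode, and each $dz$ component $\phi$ solves $\mb D^\mu\mb D_\mu\phi=0$ and $(S+1+\la)^p\phi=0$. The latter vanish by (H2). By (H1), the eigenfunction lies in $\mc U$ if $\Re\la<1$, and in the span of the $\mb T\partial_\mu$, $0\leq\mu\leq n$, otherwise.

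Next, $\partial_z\mb L=(\mb L-1)\partial_z$. If $\mb P_\la$ is the spectral projection at $\la$, it follows that
\begin{equation}\label{Eq:Intertwine}
\partial_z\mb P_\la=\mb P_{\la+1}\partial_z\qquad(\Re\la\geq0)
\end{equation}
on smooth functions. Let $V\neq0$ be a generalized eigenfunction with $\Re\la\geq1$. The spectrum is bounded to the right, so there is a multi-index $\gamma$ of maximal length with $\partial_z^\gamma V\neq0$. This derivative is independent of $z$ and has eigenvalue $\la+|\gamma|$. By the first paragraph $\la+|\gamma|=1$. Hence $\gamma=0$, and $V$ is a combination of the $\mb T\partial_\mu$.

Now let $V\in\rg\mb P$ be arbitrary. By what we just proved, $\partial_{z_\alpha}V=c^\mu_\alpha\mb T\partial_\mu$ with constants $c^\mu_\alpha$. The Lorentz generator $X_{\alpha\mu}=z_\alpha\partial_\mu-x_\mu\partial_{z_\alpha}$ satisfies $\partial_{z_\beta}\mb TX_{\alpha\mu}=\delta_{\alpha\beta}\mb T\partial_\mu$. By \eqref{Eq:Intertwine}, the same identity holds for $\mb P\mb TX_{\alpha\mu}$. Therefore $V-c^\mu_\alpha\mb P\mb TX_{\alpha\mu}$ is independent of $z$, and the first paragraph applies to its spectral components. All the spaces involved are invariant under complex conjugation.
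\end{proof}

\section{Spectral analysis of the five-dimensional profile}\label{Sec:Spectral}
\noindent
In this section $A_*$ is given by \eqref{Eq:Bizon}, and we prove Theorem \ref{Thm:Spectral}.

\subsection{Separation of variables}
Inside $\mc C^5$ we write $-t=e^\sigma c$ and $x=e^\sigma s\,\hat x$, where $c=\cosh y$, $s=\sinh y$ and $\hat x\in S^4$. The metric is $e^{2\sigma}(-d\sigma^2+dy^2+s^2g_{S^4})$, and $S=\partial_\sigma$. With $\rho=\tanh y$,
\begin{equation}\label{Eq:w}
A_*=(1-w)\,\hat x\wedge d\hat x,\qquad w=\frac{1-\rho^2}{1+\frac35\rho^2},\qquad (s^2w')'=-3w(1-w^2).
\end{equation}
Until Section \ref{Sec:H2} a prime denotes $\partial_y$. For $y>0$ we have $0<w<1$ and $w'<0$.

Over $S^4$ we split $\mathfrak{so}(5)=\mathfrak t\oplus\mathfrak l$, where $\mathfrak t=\{e\wedge\hat x\}\cong TS^4$ and $\mathfrak l=\Lambda^2TS^4$. On each sphere the connection is
\[
D=\nabla+w\Theta,\qquad (\Theta\theta)_i=[e_i\wedge\hat x,\theta],
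\]
where $\nabla$ is the Levi-Civita connection and $(e_i)$ is an orthonormal frame. Its curvature is $(1-w^2)e_i\wedge e_j$. The operator $\Theta$ is parallel and exchanges $\mathfrak t$ and $\mathfrak l$. We have $D^*\Theta=\Theta^*D$, and $\mathsf T=\Theta^*\Theta$ equals $3$ on $\mathfrak t$ and $2$ on $\mathfrak l$.

On sections we put $K=D^*D$. On 1-forms $\beta$, let $\mc H$ be the Hessian at $D$ of the Yang-Mills functional of $S^4$, and let $\mc G=\mc H+DD^*$. The Weitzenb\"ock formula (cf.\ \cite{BL81}) gives
\begin{equation}\label{Eq:Weitz}
\mc G=-\textstyle\sum_iD_iD_i+3+2(1-w^2)\Sigma,\qquad \ip{\Sigma\beta,\beta}=\sum_{i,j}\ip{e_i\wedge e_j,[\beta_i,\beta_j]}.
\end{equation}
The gradient of the functional at $D$ is $-3w(1-w^2)e_i\wedge\hat x$, so gauge invariance gives
\begin{equation}\label{Eq:Gauge}
\mc HD\theta=-3w(1-w^2)\Theta\theta .
\end{equation}

All these operators commute with $O(5)$, acting on the base and by conjugation on the values. We label the representations of $O(4)$ and $O(5)$ by Young diagrams. The fibers $\mathfrak t$ and $\mathfrak l$ have $O(4)$-types $[1]$ and $[1,1]$. The 1-forms split into the six types in the following table. For example, the first three are the trace, antisymmetric and traceless symmetric parts of a 2-tensor. The operators $\mc G$ and $\mc H$ are quadratic polynomials in $w$. Their coefficients of $w^2$ are $\mc G_2=\mathsf T-2\Sigma$ and $\mc H_2=\mc G_2-\Theta\Theta^*$, and they are scalar on each type.
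\[
\begin{array}{c|ccc|ccc}
 &\multicolumn{3}{c|}{\text{values in }\mathfrak t}&\multicolumn{3}{c}{\text{values in }\mathfrak l}\\
\text{type}&[0]&[1,1]&[2]&[1]&[1,1,1]&[2,1]\\ \hline
\text{Casimir of }O(4)&0&4&8&3&3&9\\
\Sigma&-3&-1&1&-2&-2&1\\
\mc G_2&9&5&1&6&6&0\\
\mc H_2&9&3&1&3&6&0
\end{array}
\]
The terms linear in $w$ exchange the two halves of the table.

We use Frobenius reciprocity and the classical branching rule. An irreducible representation of $O(5)$ occurs among the sections of a given type at most once. It occurs exactly when the type is obtained from its diagram by removing at most one box from each column. We call the isotypic components \emph{sectors}. In each sector our operators are matrices on a finite-dimensional multiplicity space. The sectors that occur, and their Casimir eigenvalues $C$, are
\[
[\ell],\,[\ell,1,1,1]:\ \ell(\ell+3);\qquad [\ell,1],\,[\ell,1,1]:\ (\ell+1)(\ell+2);\qquad [\ell,2],\,[\ell,2,1]:\ \ell(\ell+3)+6 .
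\]
On each type, $\nabla^*\nabla$ equals $C$ minus the Casimir eigenvalue of the type. Consequently
\begin{equation}\label{Eq:w0}
K|_{w=0}\ \text{ and }\ \mc G|_{w=0}\quad\text{both equal $C-3$ for values in $\mathfrak t$, and $C-4$ for values in $\mathfrak l$.}
\end{equation}
At $w=1$ the connection is trivial. There $\mc H\geq0$, and $\mc G$ is the Hodge Laplacian on 1-forms, so $\mc G\geq4$.

\subsection{A lower bound for the Hessian on the sphere}

\begin{lemma}\label{Lem:Hessian}
In all sectors except $[0]$ and $[1]$ we have $\mc H\geq-3w(1-w)$ for $0\leq w\leq1$.
\end{lemma}

\begin{proof}
Since $\mc H$ is quadratic in $w$,
\begin{equation}\label{Eq:Interp}
\mc H=(1-w)\mc H|_{w=0}+w\mc H|_{w=1}-w(1-w)\mc H_2,
\end{equation}
and likewise for $\mc G$. The operators $\nabla\nabla^*$ and $\nabla^*\nabla$ have the same non-zero eigenvalues. So \eqref{Eq:w0} gives $\mc H|_{w=0}\geq0$ when $C\geq4$. The sectors $[\ell,1]$, $[\ell,2]$ and $[\ell,2,1]$ contain neither the type $[0]$ nor the type $[1,1,1]$. Hence $\mc H_2\leq3$ there, and \eqref{Eq:Interp} proves the claim. The sector $[\ell,1,1,1]$ contains only the type $[1,1,1]$, and there $\mc H=C-4+6w^2\geq0$.

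In the remaining sectors $[\ell]$ and $[\ell,1,1]$, the multiplicity space of sections is spanned by one unit vector $\theta$, and $\nabla\theta\perp\Theta\theta$. In the sector $[1,1,1]$, the multiplicity space of 1-forms has the orthonormal basis $\nabla\theta/\sqrt2$, $\Theta\theta/\sqrt2$, of types $[1,1,1]$ and $[1,1]$. The diagonal entries of $\mc H$ follow from \eqref{Eq:w0} and the table, and the off-diagonal entry from \eqref{Eq:Gauge}. We find
\[
\mc H+3w(1-w)=\begin{pmatrix}3w(1+w)&-6w\\-6w&3(1+w)\end{pmatrix},
\]
which has determinant $9w(1-w)^2\geq0$.

Finally let $\ell\geq2$, so that $C\geq10$. By \eqref{Eq:Interp} for $\mc G$,
\[
\mc G\geq\min\{7-12w+9w^2,\ 6-8w+6w^2\}\geq3 .
\]
Also $K=K|_{w=0}+\mathsf Tw^2\geq7$ and $\ip{\Theta\theta,D\theta}=\mathsf Tw$. Write $\beta=bK^{-1/2}D\theta+\beta^\perp$ with $b\in\mathbb C$ and $D^*\beta^\perp=0$, and put $J=3w(1-w^2)$. By \eqref{Eq:Gauge},
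\[
\ip{\mc H\beta,\beta}\geq-\frac{J\mathsf Tw}{K}|b|^2-2J\sqrt{\frac{\mathsf T}{K}}\,|b||\beta^\perp|+3|\beta^\perp|^2\geq-\frac37\Big(Jw+\frac{J^2}3\Big)|b|^2 .
\]
The last coefficient equals $-\frac97w(1-w)\cdot w(1+w)(2-w^2)$. Since $w(1+w)(2-w^2)\leq2w(2-w^2)<\frac73$, the claim follows.
\end{proof}

\subsection{Proof of (H1)}
Let $a$ be a mode of rate $\la$ with $\Re\la\geq1$.

\emph{Step 1: change of gauge.} The operator $S$ is invertible on the functions annihilated by $(S+\la)^p$. Solve $S\theta=-a(S)$ in this space and replace $a$ by $a+\mb D\theta$. Since $A_*(S)=0$, the new form vanishes on $S$, and it is still smooth on $\mc C^5$. This linear map is injective. Indeed, $a=-\mb D\theta$ forces $\partial_t\theta=0$, and then $\theta=0$ by \eqref{Eq:Euler}. The six translations are linearly independent. So it suffices to show that, in the new gauge, the solutions form a space of dimension at most six if $\la=1$, and vanish otherwise.

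In this gauge $a$ is a $\sigma$-dependent 1-form on hyperbolic space, and the linearized equations are
\begin{equation}\label{Eq:Hyp}
\partial_\sigma^2a+2\partial_\sigma a+\mb Ha=0,\qquad \mb D^*a=0 .
\end{equation}
Here $\mb H$ is the Yang-Mills Hessian on hyperbolic space. The second equation follows from $\mb D^*\partial_\sigma a=0$ because $\la\neq0$. For $\alpha=\gamma\,dy+\beta$, with $\beta$ tangent to the spheres, the norm of $\alpha$ and the quadratic form of $\mb H$ are
\[
\int\big(s^2|\beta|^2+s^4|\gamma|^2\big)dy,\qquad \int\big(s^2|\beta'-D\gamma|^2+\ip{\mc H\beta,\beta}+2s^2w'\Re\ip{\Theta\gamma,\beta}\big)dy,
\]
where the norms under the integrals are those of $L^2(S^4)$.

\emph{Step 2: the radial system.} Suppose first that $a=e^{-\la\sigma}\alpha$, and put $\kappa=\la-1$. We may assume that $\alpha$ lies in one sector. Then \eqref{Eq:Hyp} says that $\mb H\alpha=(1-\kappa^2)\alpha$ and
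\begin{equation}\label{Eq:Gauss}
(s^4\gamma)'=s^2D^*\beta .
\end{equation}
Put $\psi=s\beta$ and $\chi=s^2\gamma$. Using \eqref{Eq:Gauss} to eliminate the first derivatives from the eigenvalue equation, we obtain
\begin{equation}\label{Eq:Radial}
\begin{aligned}
-\psi''+s^{-2}\mc G\psi+\kappa^2\psi&=2s^{-2}(cD-sw'\Theta)\chi,\\
-\chi''+\big(3+s^{-2}(6+K)\big)\chi+\kappa^2\chi&=2s^{-2}(cD-sw'\Theta)^*\psi .
\end{aligned}
\end{equation}
This is a system $-\Psi''+V\Psi+\kappa^2\Psi=0$ for $\Psi=(\psi,\chi)$, with $V$ Hermitian. For $\zeta=s\chi$, the second equation and \eqref{Eq:Gauss} give
\begin{equation}\label{Eq:zeta}
-\zeta''+s^{-2}(2+K)\zeta+\kappa^2\zeta=-2w'\Theta^*\psi,\qquad (s\zeta)'=sD^*\psi .
\end{equation}
Smoothness of $a$ means that $c^\la\alpha$ is a smooth 1-form on the closed ball $\{\rho\leq1\}$. Hence $\Psi=O(y^2)$ as $y\to0$. Moreover, $e^{\kappa y}\psi$ and $e^{\kappa y}\zeta$ are smooth functions of $e^{-2y}$ near infinity. We denote their limits by $\psi_\infty$ and $\zeta_\infty$.

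\emph{Step 3: $\kappa$ is real.} Integration by parts gives
\[
\Im(\kappa^2)\int_0^Y|\Psi|^2dy=\Im\ip{\Psi',\Psi}(Y).
\]
If $\Re\kappa>0$ and $\Psi\neq0$, the right side tends to zero, so $\kappa>0$. If $\kappa\neq0$ is imaginary, we get $\psi_\infty=0$. By \eqref{Eq:zeta} we have $(1-\kappa)\zeta_\infty=D^*\psi_\infty$, so $\zeta_\infty=0$ too. The pair $(\psi,\zeta)$ solves a Schr\"odinger system whose potential is $O(e^{-2y})$, and it is itself $O(e^{-2y})$. The Volterra equation from infinity shows that it vanishes. From now on $\kappa\geq0$.

\emph{Step 4: sectors other than $[0]$ and $[1]$.} Put $\theta=\int_y^\infty\gamma$ and $u=s(\beta+D\theta)$. Then $\alpha+\mb D\theta=u/s$ has no $dy$ component. Since $\mb H\mb D\theta=0$, the tangential part of the eigenvalue equation becomes
\[
-u''+s^{-2}\mc Hu=-\kappa^2s\beta-sD\theta .
\]
We have $\gamma,\theta=O(e^{-(3+\kappa)y})$ at infinity and $u=O(y)$ at zero. By \eqref{Eq:Gauss}, $\int s^2\ip{\beta,D\theta}=\int s^4|\gamma|^2$. Pairing the equation with $u$ produces no boundary terms, and Lemma \ref{Lem:Hessian} gives
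\begin{equation}\label{Eq:Neg}
\int_0^\infty\Big(|u'|^2-\frac{3w(1-w)}{s^2}|u|^2\Big)dy\leq-\int_0^\infty s^4|\gamma|^2dy .
\end{equation}
The positive function $u_0=\rho(1+\rho^2)^{-1/2}$ satisfies
\[
-\frac{u_0''}{u_0}-\frac{3w(1-w)}{s^2}=(1-\rho^2)\frac{5+5\rho^2+135\rho^4+111\rho^6}{(1+\rho^2)^2(5+3\rho^2)^2}>0 .
\]
Substituting $u=u_0f$ shows that the left side of \eqref{Eq:Neg} is positive unless $u=0$. Hence $u=0$ and $\gamma=0$, so that $\alpha=0$.

\emph{Step 5: the sectors $[0]$ and $[1]$.} In the sector $[0]$ there is no $\chi$, and $\mc G=9w^2-3$. Smooth solutions are $O(y^3)$ at zero. By \eqref{Eq:w}, $\Psi^0=-s^2w'$ is a positive solution for $\kappa=0$.

In the sector $[1]$, let $\theta$ be the unit section. We use the orthonormal basis $\nabla\theta$, $\Theta\theta/\sqrt3$, of types $[0]$ and $[1]$. As in the proof of Lemma \ref{Lem:Hessian},
\[
D=\begin{pmatrix}1\\ \sqrt3w\end{pmatrix},\qquad \Theta=\begin{pmatrix}0\\ \sqrt3\end{pmatrix},\qquad K=1+3w^2,\qquad \mc G=\begin{pmatrix}1+9w^2&-2\sqrt3w\\-2\sqrt3w&6w^2\end{pmatrix}.
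\]
All off-diagonal entries of $V$ are therefore negative. Using \eqref{Eq:w}, one checks that
\[
\Psi^0=\big(-scw',\ \sqrt3(1-w^2),\ -sw'\big)
\]
solves \eqref{Eq:Radial} with $\kappa=0$. This solution comes from the spatial translations, and its components are positive.

In both sectors put $f_i=\Psi_i/\Psi_i^0$. Then
\[
\int_0^\infty\Big(\sum_i(\Psi_i^0)^2|f_i'|^2+\sum_{i<j}|V_{ij}|\Psi_i^0\Psi_j^0|f_i-f_j|^2+\kappa^2|\Psi|^2\Big)dy=0,
\]
since the boundary terms $(\Psi^0_i)^2f_i'\bar f_i$ vanish at both ends. So $\Psi=0$ if $\kappa>0$, and $\Psi$ is a multiple of $\Psi^0$ if $\kappa=0$. The two representations have dimensions $1$ and $5$. This gives six solutions in total, and every non-zero combination of them has $\psi_\infty\neq0$.

\emph{Step 6: Jordan chains.} It remains to exclude $a=e^{-\sigma}(\alpha_1+\sigma\alpha_0)$ with $\alpha_0\neq0$. By \eqref{Eq:Hyp}, the corresponding $\Psi_0$ and $\Psi_1$ both solve \eqref{Eq:Radial} with $\kappa=0$. Since $\log(-t)=\sigma+\log c$, smoothness of $a$ means that $\Psi_1-(\log c)\Psi_0$ has the asymptotics described in Step 2. The Wronskian $\ip{\Psi_1',\Psi_0}-\ip{\Psi_1,\Psi_0'}$ is constant. It vanishes at $y=0$ and tends to $|\psi_{0,\infty}|^2\neq0$ at infinity, a contradiction. This proves (H1). \qed

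\begin{remark}\label{Rem:Neutral}
In the sector $[1,1,1,1]$ we have $\mc G=6w^2$. For $\la=0$, the substitution $\psi=e^yf(q)$ with $q=e^{-2y}$ gives $qf_{qq}=6w^2(1-q)^{-2}f$. Since $w=O(q)$, this equation is regular at $q=0$. The solution that is regular at the center is therefore a mode of rate $0$. Neither the gauge transformations nor the Poincar\'e algebra contain this representation, so the mode does not come from a symmetry.
\end{remark}

\subsection{Proof of (H2)}\label{Sec:H2}
Put $q=e^{-2y}$, $r=1-q$ and $v=1-w$. From now on a prime denotes $\partial_q$. Let $\phi$ be a non-zero scalar mode with $\Re\la\geq0$, lying in one sector, and write $\phi=e^{-(1+\la)\sigma}s^{-2}e^{(1-\la)y}f(q)$. Then $f/r^2$ is smooth on $[0,1]$, and
\begin{equation}\label{Eq:f}
qf''+\la f'=r^{-2}Mf,\qquad M=2+K .
\end{equation}
In the sectors $[\ell]$, $\ell\geq1$, and $[\ell,1,1]$, the matrix $M$ is the scalar $C-1+3w^2$ and $C-2+2w^2$, respectively. In the sector $[\ell,1]$,
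\begin{equation}\label{Eq:M}
M=\begin{pmatrix}C-1+3w^2&-2\sqrt C\,w\\-2\sqrt C\,w&C-2+2w^2\end{pmatrix}.
\end{equation}
The off-diagonal entry arises because $\Theta^*\nabla$ maps a coclosed 1-form, viewed as a section of $\mathfrak t$, to its exterior derivative up to sign, and the Hodge Laplacian equals $C$.

Put $\sn=M_wM^{-1}$, $\eta=r^2f'$ and $\Pi=\eta'-w'\sn\eta$. Equation \eqref{Eq:f} reads $Mf=q\eta'+(\la+2q/r)\eta$. We differentiate this identity, and use it again to eliminate $M'f=w'\sn Mf$. The result is
\begin{equation}\label{Eq:Pi}
q\Pi'+\Big(1+\la+\frac{2q}r\Big)\Pi=r^{-2}\big(K-b_1\sn-b_2\sn_w\big)\eta ,
\end{equation}
where $b_1=r^2(qw')'$ and $b_2=qr^2(w')^2$. From $w=5q/(2+q+2q^2)$ and $\rho=r/(1+q)$ we find
\[
\rho\,qw'=wv,\qquad b_1=\tfrac52v\big(1-\tfrac35w-\tfrac65w^2\big),\qquad b_2=\tfrac52wv^2\big(1+\tfrac35w\big).
\]

For a smooth weight $0<\mu(w)\leq1$, define
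\[
\mc E=\mu|\eta|^2-qr^2\ip{M^{-1}\Pi,\Pi},\qquad Z=2-(1-\mu)M+b_1\sn+b_2\sn_w .
\]
By \eqref{Eq:Pi},
\begin{equation}\label{Eq:Ederiv}
\begin{aligned}
\mc E'={}&w'\mu_w|\eta|^2+2\mu w'\Re\ip{\sn\eta,\eta}+qr^2w'\ip{M^{-1}\sn\Pi,\Pi}\\
&+r^2\Big(1+2\Re\la+\frac{6q}r\Big)\ip{M^{-1}\Pi,\Pi}+2\Re\ip{M^{-1}Z\eta,\Pi}.
\end{aligned}
\end{equation}
Write $\hat X=M^{-1/2}XM^{1/2}$. The matrix $\hat\sn$ is symmetric. Since $\sn_w=2\mathsf TM^{-1}-\sn^2$, so is $\hat Z$. Hence $\|\hat Z\|$ is the spectral radius of $Z$.

\begin{lemma}\label{Lem:Ineq}
In each sector there are a weight $\mu$ and functions $\nu$ and $M_->0$, with $\Re\sn\geq-\nu$ and $M\geq M_-$, such that for $0<w<1$
\begin{equation}\label{Eq:Ineq}
h:=3-wv\Big(3\nu-\frac{\mu_w}\mu\Big)>2\rho+\sqrt{1-\rho^2}\,\frac{\|\hat Z\|}{\sqrt{\mu M_-}} .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{Sec:App}. We show that $\mc E$ must change sign from positive to negative, and that \eqref{Eq:Ineq} forbids this.

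If $\eta(0)=0$, then $f'(0)=0$ and $Mf(0)=\la\eta(0)=0$. The recursion for the Taylor coefficients at $q=0$ then shows that they all vanish. As $q=0$ is a regular singular point, this would give $f=0$. Hence $\mc E(0)>0$.

At the regular singular point $q=1$ we have $f=r^p(f_0+O(r))$ with $p\geq2$, $f_0\neq0$ and $M(1)f_0=p(p-1)f_0$. Therefore
\[
\mc E=p^2r^{2p+2}|f_0|^2\Big(\mu-\frac{(p+1)^2}{p(p-1)}+o(1)\Big)<0\qquad\text{near }q=1 .
\]

At the first zero of $\mc E$ we thus have $\mc E'\leq0$. There both terms of $\mc E$ have the same value $e$. It is positive, because $(\eta,\Pi)$ is a non-zero solution of a linear first-order system. The eigenvalues of $\hat\sn$ are those of $\sn$, so $\hat\sn\geq-\nu$. We also have $\rho(1+6q/r)=3-2\rho$ and $2\rho\sqrt q/r=\sqrt{1-\rho^2}$. So \eqref{Eq:Ederiv} and \eqref{Eq:Ineq} give
\[
\frac{\rho q\,\mc E'}{e}\geq h-2\rho-\sqrt{1-\rho^2}\,\frac{\|\hat Z\|}{\sqrt{\mu M_-}}>0 .
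\]
This contradiction proves (H2) and completes the proof of Theorem \ref{Thm:Spectral}. \qed

\section{Stability analysis in similarity variables}
\noindent
We return to the setting of Theorem \ref{Thm:Principle}. From here on all functions are real.

\begin{proposition}\label{Prop:LP}
There is a continuous map $\mb C$ from a neighborhood of zero in $H^N(\B^d)$ to $\rg\mb P$, with
\[
\mb C(\Phi_0)=\mb P\Phi_0+O(\|\Phi_0\|_{H^N}^2),
\]
that has the following property. If $\Phi_0$ is smooth and $\mb C(\Phi_0)=0$, then the solution of \eqref{Eq:Phi} with $\Phi(0)=\Phi_0$ is smooth on $[0,\infty)\times\overline{\B^d}$, and $\|\Phi(\tau)\|_{H^N}\lesssim e^{-\omega\tau}\|\Phi_0\|_{H^N}$.
\end{proposition}

\begin{proof}
Since $H^N(\B^d)$ is an algebra, $\mb Q$ is a bounded quadratic map on it. We use the Lyapunov-Perron method. By \eqref{Eq:Dich}, the right side of
\[
\Phi(\tau)=\mb S(\tau)(1-\mb P)\Phi_0+\int_0^\tau\mb S(\tau-\tau')(1-\mb P)\mb Q(\Phi(\tau'))\,d\tau'-\int_\tau^\infty\mb S(\tau-\tau')\mb P\mb Q(\Phi(\tau'))\,d\tau'
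\]
is a contraction on a small ball for the norm $\sup_{\tau\geq0}e^{\omega\tau}\|\Phi(\tau)\|_{H^N}$. The fixed point has norm $O(\|\Phi_0\|_{H^N})$ and depends continuously on $\Phi_0$. It is a mild solution of \eqref{Eq:Phi} with initial value $\Phi_0-\mb C(\Phi_0)$, where
\[
\mb C(\Phi_0)=\mb P\Phi_0+\int_0^\infty\mb S(-\tau)\mb P\mb Q(\Phi(\tau))\,d\tau .
\]
A solution of a semilinear symmetric hyperbolic system with smooth data remains smooth as long as it is bounded. This gives the last assertion.
\end{proof}

\section{Back to physical coordinates: Proof of Theorem \ref{Thm:Principle}}
\noindent
Let $d\geq n+m$, and let $V_1,\dots,V_m$ be a real basis of $\mc U$. By Proposition \ref{Prop:Range} there is a subspace $\mathfrak p_0\subset\mathfrak p$ such that
\[
\mb J:\mathfrak p_0\times\R^m\to\rg\mb P,\qquad \mb J(X,\zeta)=\mb P\mb TX+\zeta_jV_j,
\]
is an isomorphism. We identify $\R^m$ with the first $m$ of the $z$ directions.

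\subsection{Construction of the open set}
We first describe how to correct the Gauss constraint. Given a smooth spatial connection $A$ and a smooth function $f$, let $\mc P_{\epsilon,x}$ denote parallel transport from $\epsilon x$ to $x$ along the ray, and put
\[
(\mc R_Af)_j(x)=-x_j\int_0^1\epsilon^{d-1}\mc P_{\epsilon,x}f(\epsilon x)\,d\epsilon .
\]
Then $\mc R_Af$ is smooth and $\mb D_j(\mc R_Af)_j=-f$. On a ball about the origin it depends only on the values of $A$ and $f$ in that ball. If $A$ and $f$ have compact support, then $\mc R_Af$ is homogeneous of degree $1-d$ near infinity, so it lies in $H^\infty(\R^d)$.

Let $(a^j,e^j)$ be the first two components of $V_j$. By Lemma \ref{Lem:Modes} they satisfy the linearized Gauss constraint on $\overline{\B^n}$. Extend them smoothly to $\R^n$, and correct $e^j$ with the $n$-dimensional operator $\mc R_{A_*}$. The constraint then holds on $\R^n$, and nothing has changed in the unit ball.

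For $z^0\in\R^m$, let $W$ be the linearized data on $\R^d$ whose first two components are
\[
a=(z_j-z_j^0)a^j,\qquad e=(z_j-z^0_j)e^j,
\]
and whose third component is the linearized curvature of $a$. They satisfy the linearized constraints, and on $\B^d$
\begin{equation}\label{Eq:Shift}
W(x,z+\zeta)=W(x,z)+\zeta_jV_j(x).
\end{equation}
Since $\mb J$ is onto, we can choose $z^0$ and $X_0\in\mathfrak p_0$ such that
\begin{equation}\label{Eq:X0}
\mb PW+\mb P\mb TX_0=0 .
\end{equation}

Take a cutoff $\varphi\in C_c^\infty(\R^d)$ that equals one on $\B^d_3$, and set
\[
A_\varepsilon=\varphi\,(A_*+\varepsilon a),\qquad \tilde E=\varphi\,(\partial_tA_*+\varepsilon e),\qquad E_\varepsilon=\tilde E+\mc R_{A_\varepsilon}(\mb D_j\tilde E_j).
\]
Here $A_*$ is evaluated at $t=-1$, and $\mb D$ belongs to $A_\varepsilon$. Then $(A_\varepsilon,E_\varepsilon)\in\mc D$. On $\B^d_3$ the Gauss defect of $(A_\varepsilon,\tilde E)$ is $O(\varepsilon^2)$ with all its derivatives, and so is the correction. With $N'=N+d+4$ we define
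\[
\mc O=\big\{(A,E)\in\mc D:\|(A,E)-(A_\varepsilon,E_\varepsilon)\|_{H^{N'}(\B_3^d)}<\varepsilon^2\big\}.
\]
This set is open and non-empty. We show that it has the required properties if $\varepsilon$ is small. The implicit constants below depend neither on $\varepsilon$ nor on the data in $\mc O$.

\subsection{Choice of the singular point}
Let $A$ be the solution with data in $\mc O$. By energy estimates for \eqref{Eq:Sys} and finite speed of propagation, it exists and is smooth on
\[
\Omega=\{|t+1|\leq\tfrac14,\ |(x,z)|\leq\tfrac52\},
\]
and $\|A-A_*\|_{C^{N+2}(\Omega)}\lesssim\varepsilon$.

For $(Y,\zeta)$ in the closed unit ball of $\mathfrak p_0\times\R^m$, let $g$ be the map $\exp(\varepsilon(X_0+Y))$ followed by the translation $z\mapsto z+\zeta$. It maps the base of $\Gamma$ into the interior of $\Omega$. The function $\Phi_0=\mb U[g^*A]-\mb U_*$ is smooth, and it depends continuously on $(Y,\zeta)$ in $H^N(\B^d)$. The solution $A_*$ is invariant under translations in $z$. Also, the factor $\exp(\varepsilon(X_0+Y))$ changes the contribution of $A-A_*$ only by $O(\varepsilon^2)$. Hence \eqref{Eq:Shift} gives
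\[
\Phi_0=\varepsilon\big(\mb T(X_0+Y)+W+\zeta_jV_j\big)+O(\varepsilon^2)\qquad\text{in }H^N(\B^d).
\]
By \eqref{Eq:X0} and Proposition \ref{Prop:LP},
\[
\mb C(\Phi_0)=\varepsilon\,\mb J(Y,\zeta)+O(\varepsilon^2).
\]
For small $\varepsilon$, the continuous map $(Y,\zeta)\mapsto(Y,\zeta)-\varepsilon^{-1}\mb J^{-1}\mb C(\Phi_0)$ therefore sends the closed unit ball into itself. By Brouwer's theorem it has a fixed point, and there $\mb C(\Phi_0)=0$.

Fix the corresponding $g$. Since $g^*A$ solves \eqref{Eq:YM}, the data $\mb U[g^*A]$ satisfy the constraints. By \eqref{Eq:Constr} and Proposition \ref{Prop:LP}, they launch a temporal gauge solution $\hat A\in C^\infty(\Gamma)$ of \eqref{Eq:YM} that obeys \eqref{Eq:Conv}. By uniqueness for \eqref{Eq:Sys}, it is gauge equivalent to $g^*A$ near the base of $\Gamma$. This proves (2).

Suppose that $A$ extended smoothly to $[-1,1]\times\R^d$. The compact set $g(\overline\Gamma)$ lies in the union of this slab and $\Omega$, so $g^*A$ would be smooth on $\overline\Gamma$, including the vertex. By uniqueness it would be gauge equivalent to $\hat A$ on all of $\Gamma$, and $\hat F$ would be bounded. But \eqref{Eq:Conv} gives $\sup|\hat F(t,\cdot)|\gtrsim t^{-2}$ as $t\to0^-$. This proves (1), and with it Theorems \ref{Thm:Principle} and \ref{Thm:Main}. \qed

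\appendix
\section{Proof of Lemma \ref{Lem:Ineq}}\label{Sec:App}
\noindent
We have $\rho^2=v/(1+\frac35w)$ and $0\leq b_2\leq0.45$. Since $b_1=\frac52-4w-\frac32w^2+3w^3$,
\[
0\leq b_1\leq\tfrac52-4w\quad\text{for }w\leq\tfrac12,\qquad |b_1|\leq\tfrac12\quad\text{for }w\geq\tfrac12 .
\]
By Cauchy-Schwarz, \eqref{Eq:Ineq} holds wherever $h>0$ and
\begin{equation}\label{Eq:CS}
h^2-4>\|\hat Z\|^2/(\mu M_-).
\end{equation}

\emph{The scalar sectors.} Take $\mu=1$, $\nu=0$ and $M_-=3$. Since $M\geq\mathsf T(1+w^2)$, we have $0\leq\sn\leq\min\{1,2w\}$ and $-1\leq\sn_w\leq2$. Hence $|Z|\leq2+0.79+0.9=3.69$. Then \eqref{Eq:CS} holds, because $3.69^2/3<5$.

\emph{The sectors $[\ell,1]$.} From \eqref{Eq:M}, $\Delta:=\det M=(C-1)(C-2)+(C-8)w^2+6w^4$ and
\begin{equation}\label{Eq:n}
\sn=\frac1\Delta\begin{pmatrix}2(C-6)w+12w^3&-2\sqrt C\,(C-1-3w^2)\\-2\sqrt C\,(C-2-2w^2)&12w^3-4w\end{pmatrix}.
\end{equation}

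Let first $\ell\geq2$, so that $C\geq12$. We have $K=v(C-6)+wK|_{w=1}+v^2\mathsf T$, and the eigenvalues of $K|_{w=1}$ are $C-1\pm\sqrt{1+4C}\geq4$. So we may take $M_-=6$. The diagonal entries of \eqref{Eq:n} lie in $[-0.01,0.22]$, and the off-diagonal entries are bounded by $0.70$ and $0.63$ in modulus. Thus we may take $\nu=0.7$, and we have $\|\hat\sn\|\leq0.9$ and $\|\widehat{\sn_w}\|\leq1$. With $\mu=1$ we get
\[
\|\hat Z\|\leq2.45+0.9|b_1|,\qquad h^2-4\geq5-12.6\,wv .
\]
For $w\geq\frac12$, \eqref{Eq:CS} follows from $1.85>2.9^2/6$. For $w\leq\frac12$ it follows from
\[
5-12.6\,wv-\tfrac16(4.7-3.6w)^2\geq1.31-6.96w+10.44w^2>0 .
\]

\emph{The sector $[1,1]$.} Here $C=6$ and $\Delta=20-2w^2+6w^4\geq19.83$. We have
\[
K=\mathsf T^{1/2}\begin{pmatrix}1+w^2&-2w\\-2w&1+w^2\end{pmatrix}\mathsf T^{1/2}\geq2v^2 .
\]
Take $M_-=2+2v^2$ and $\mu=\frac12(1+w)$. Then $\mu M_-=2-w^2+w^3\geq1.36^2$. By \eqref{Eq:n}, we may take for $\nu$ any upper bound of
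\[
\big(\sqrt6(9-5w^2)+4w-12w^3\big)/\Delta .
\]
The numerator is at most $22.34$, and it decreases for $w\geq0.2$.

The eigenvalues of $\sn$ are the roots of $\Delta X^2-\Delta_wX-24(1-w^2)$, so $\|\hat\sn\|\leq1.2$. Put $Z^\flat=Z+b_2\Delta_w\Delta^{-1}\sn$. We have $b_2|\Delta_w|\leq0.45$ for $w\leq\frac12$, and $b_2|\Delta_w|\leq1.25$ for $w\geq\frac12$. Hence $\|\hat Z-\hat Z^\flat\|$ is at most $0.03$ and $0.08$ on these two intervals, respectively. A direct computation gives
\[
Z^\flat=\begin{pmatrix}\mathsf a-\mathsf d&-2\sqrt6\,g_1\\-2\sqrt6\,g_2&\mathsf a+\mathsf d\end{pmatrix},
\]
where
\[
\mathsf a=2-\frac{v(9+5w^2)}4+\frac{p_0}\Delta,\qquad \mathsf d=\frac{v(1+w^2)}4-\frac{p_3}\Delta,\qquad g_i=\frac{p_i}\Delta-\frac{wv}2,
\]
and
\begin{align*}
p_0&=wv(-10+5w+129w^2-54w^3-90w^4),& p_1&=\tfrac12v(25-15w-75w^2+21w^3+36w^4),\\
p_3&=wv(10-5w-9w^2),& p_2&=v(10-6w-27w^2+7w^3+12w^4).
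\end{align*}
Since $|\mathsf d|\leq\frac14$, the spectral radius of $Z^\flat$ is at most $|\mathsf a|+(\frac1{16}+24|g_1g_2|)^{1/2}$.

We now divide $[0,1]$ into eight intervals and bound each term separately on each of them. Endpoint values suffice, in view of the following facts.
\begin{itemize}
\item The function $2-\frac14v(9+5w^2)$ is increasing, and $\Delta$ has a single minimum, at $w^2=\frac16$.
\item The polynomial $p_0$ is monotone between a minimum $\geq-0.85$ in $[0.1,0.2]$, a maximum $\leq3.9$ in $[0.6,0.7]$, and a minimum $\geq-0.42$ in $[0.9,1]$.
\item The polynomials $p_1$ and $p_2$ decrease to single minima in $[0.7,0.8]$, which are $\geq-1.03$ and $\geq-0.75$, and then increase.
\item For $b>0$, the function $2\rho+b\sqrt{1-\rho^2}$ is concave in $\rho$, with maximum $\sqrt{4+b^2}$ at $\rho=2/\sqrt{4+b^2}$.
\end{itemize}
In the table, $R$ denotes the right side of \eqref{Eq:Ineq}.
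\[
\begin{array}{c|ccc|c|cc}
w&|\mathsf a|\leq&24|g_1g_2|\leq&\|\hat Z\|\leq&\nu&R\leq&h\geq\\ \hline
{[0,0.1]}&0.29&7.53&3.08&1.13&2.73&2.77\\
{[0.1,0.2]}&0.13&4.15&2.22&1.13&2.57&2.59\\
{[0.2,0.3]}&0.36&1.73&1.73&1.13&2.38&2.44\\
{[0.3,0.5]}&0.88&0.41&1.60&1.13&2.30&2.31\\
{[0.5,0.6]}&1.12&0.45&1.92&0.99&2.35&2.41\\
{[0.6,0.7]}&1.34&0.62&2.25&0.88&2.48&2.50\\
{[0.7,0.8]}&1.57&0.53&2.42&0.75&2.50&2.64\\
{[0.8,1]}&2.10&0.35&2.83&0.75&2.68&2.72
\end{array}
\]
In every row $R<h$, which proves the lemma. \qed

\end{document}
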